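# The Bloch–Kato conjecture for the adjoint of a modular form, in every weight and level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a newform of weight $k\ge2$, and let $p$ be an odd prime such that $\bar\rho_f|_{G_{\mathbf Q(\zeta_p)}}$ is absolutely irreducible. We prove the $p$-part of the Bloch–Kato Tamagawa number conjecture for $L(\mathrm{ad}^0f,1)$, with no condition on the weight, the level or the local representation at $p$. Diamond, Flach and Guo proved this when $p>k$ and $p$ does not divide the level. The main new ingredient is a reciprocity law which computes Poincaré duality on completed cohomology in terms of the dual exponential map.

## 1. Introduction

### 1.1 The theorem

Let $f=\sum a_rq^r$ be a newform of weight $k\ge2$, of any level and character, and let $p$ be an odd prime. Let $E/\mathbf Q_p$ be finite, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbf F$. We fix an isomorphism $\bar E\cong\mathbf C$ and enlarge $E$ when convenient. We write $\sim$ for equality up to $\mathcal O^\times$, and $\chi$ for the cyclotomic character.

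Let $V$ be the $E$-adic realization of the motive of $f$, let $V^\circ$ be a stable lattice, and put $\bar\rho=V^\circ/\varpi$. Our only hypothesis is:

**(TW)** $\bar\rho|_{G_{\mathbf Q(\zeta_p)}}$ is absolutely irreducible.

Put $A=\mathrm{ad}^0V$ and $B=A(1)$, with lattices $A^\circ$ and $B^\circ$. They are Tate dual under the trace form. Let $S$ be a finite set of primes containing $2$, $p$ and the divisors of the level. Let $L^S(A,s)$ be the adjoint $L$-function without its Euler factors at $S$.

**The period.** Let $D=D_{\rm dR}(V)$. Then $\mathrm{Fil}^0D_{\rm dR}(A)$ consists of the traceless endomorphisms of $D$ preserving the Hodge line. It is dual to $t_B=D_{\rm dR}(B)/\mathrm{Fil}^0$. Choose a basis $\tau,\nu$ of it, with $\nu$ nilpotent and $\tau=1$ on the Hodge line. The comparison isomorphisms identify $D\otimes\mathbf C$ with $V\otimes\mathbf C$, so complex conjugation $F_\infty$ acts on it. Put
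$$\Omega(\nu)=(2\pi i)^2\operatorname{tr}(F_\infty\nu).$$
Up to $\mathcal O^\times$, this is Deligne's period of $B$ relative to $B^\circ$ and $\tau\wedge\nu$. Indeed, $(B^\circ)^+$ is $2\pi i$ times the orthogonal complement of $F_\infty$ in $A^\circ$, the form $\operatorname{tr}([x,y]z)$ is unimodular on $A^\circ$, and $[\tau,\nu]=2\nu$.

**The local volumes.** The local components of $f$ are generic. Hence $H^0(\mathbf Q_\ell,B)=0$ for all $\ell$, and $\exp:t_B\to H^1_f(\mathbf Q_p,B)$ is an isomorphism. Define $d\in\mathbf Z$ by requiring that the image of $H^1_f(\mathbf Q_p,B^\circ)$ in $t_B$ have determinant $\varpi^{-d}\mathcal O\,(\tau\wedge\nu)^{-1}$. The logarithmic Bloch–Kato volumes of the groups $H^1_f(\mathbf Q_\ell,B^\circ)$ are
$$c_\ell=\operatorname{length}H^0(\mathbf Q_\ell,B/B^\circ)\quad(\ell\ne p),\qquad c_p=\operatorname{length}H^0(\mathbf Q_p,B/B^\circ)+d.$$

**Theorem A.** *Assume (TW). Then $L^S(A,1)/\Omega(\nu)\in E^\times$, and*
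$$\operatorname{ord}_\varpi\frac{L^S(A,1)}{\Omega(\nu)}=\operatorname{length}H^1_f(\mathbf Q,B/B^\circ)+\sum_{\ell\in S}c_\ell .$$

This is the $\varpi$-part of the Tamagawa number conjecture [BK] for $B$. The global $H^0$ terms of the conjecture vanish by (TW).

**Corollary.** *Let $\mathcal E/\mathbf Q$ be an elliptic curve, and $p$ an odd prime with $\mathcal E[p]$ absolutely irreducible over $\mathbf Q(\zeta_p)$. The $p$-part of the Bloch–Kato conjecture holds for $L(\mathrm{Sym}^2\mathcal E,2)$, whatever the reduction of $\mathcal E$ at $p$.*

We do not treat $p=2$, primes where (TW) fails, or the value at $s=0$.

### 1.2 Previous results

Building on Hida's congruence formula and on Wiles [W], Diamond, Flach and Guo [DFG] proved Theorem A when $p$ divides neither $k!$ nor the level. For ordinary families see also [IKMU].

Outside that range the classical Hecke algebras need not be complete intersections, and then Wiles' numerical criterion fails. Böckle, Khare and Manning [BKM] computed the failure caused by Steinberg conditions away from $p$, and asked how it relates to $L$-values. The survey [IKM] announces work of Diamond, Iyengar, Khare and Manning proving further cases of the conjecture, with $k\ge p$ or $p$ dividing the level, using congruence ideals of local deformation rings. I have not seen that work. The announcement does not claim the general case.

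### 1.3 Method and credits

We apply the numerical criterion to a slice of the big Hecke algebra, which is a complete intersection. The problem is then to compare the congruence number of this non-classical slice with the Petersson norm. We do this in §§8–9 by identifying Poincaré duality with the class of Colmez's extension $D\boxtimes\mathbf P^1$, and then evaluating a class in $H^3(\mathfrak{sl}_2)$.

Several ideas come from elsewhere.

- The Kirillov model of completed cohomology is due to Colmez and Wang [CW]. They prove its injectivity modulo $p$ when $\bar\rho|_{G_{\mathbf Q_p}}$ is not scalar. We construct a variant and prove what we need about it, including the scalar case.
- Our treatment of the scalar case uses a determinantal deformation ring, in the spirit of Calegari–Geraghty, Manning and [BKM].
- Computing the lower nilpotent element from the Casimir operator is Dospinescu's idea [Do].
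- In §7 we use a density argument of Emerton–Paškūnas, and Tung's idea of combining Colmez's functor with patching.

## 2. Reduction to a reciprocity law

Let $G_S$ be the Galois group of the maximal extension of $\mathbf Q$ unramified outside $S$ and $\infty$. Under (TW), $H^1_f(\mathbf Q,A)=0$ by [NT]. By genericity, $H^1_f(\mathbf Q_\ell,A)=H^1(\mathbf Q_\ell,A)$ for $\ell\neq p$, and $H^1_f(\mathbf Q_p,A)=\ker\exp^*$. The Euler characteristic formula now shows that $H^2(G_S,A)=0$ and that
$$\exp^*:H^1(G_S,A)\xrightarrow{\ \sim\ }\mathrm{Fil}^0D_{\rm dR}(A).\tag{2.1}$$

**Theorem B.** *Assume (TW). Then*
$$\operatorname{Fitt}H^2(G_S,A^\circ)\cdot\textstyle\bigwedge^2\exp^*H^1(G_S,A^\circ)=\dfrac{L^S(A,1)}{\Omega(\nu)}\,\mathcal O\,(\tau\wedge\nu).$$

*Theorem B implies Theorem A.* Poitou–Tate duality gives the exact sequence
$$0\to H^1(G_S,A^\circ)\to\frac{H^1(\mathbf Q_p,A^\circ)}{H^1_f}\to H^1_f(\mathbf Q,B/B^\circ)^\vee\to H^2(G_S,A^\circ)\to\bigoplus_{\ell\in S}H^0(\mathbf Q_\ell,B/B^\circ)^\vee\to0 .$$
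By local duality, the image of the second term under $\exp^*$ has determinant $\varpi^d\mathcal O(\tau\wedge\nu)$. Now count lengths. ∎

## 3. Completed cohomology

Put $G=\mathrm{GL}_2(\mathbf Q_p)$, $G_p=G_{\mathbf Q_p}$, $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $d(a)=\left(\begin{smallmatrix}a&0\\0&1\end{smallmatrix}\right)$. Let $N=u(\mathbf Q_p)$ and $P=N\,d(\mathbf Q_p^\times)$. Let $e_+,h,e_-$ be the standard basis of $\mathfrak{sl}_2$. Let $K_m\subset\mathrm{SL}_2(\mathbf Z_p)$ be the principal congruence subgroup of level $p^m$, for $m\geq 1$.

The tower $Y_\infty$ of modular curves classifies elliptic curves with a basis $(e_1,e_2)$ of the adelic Tate module. Put $n=k-2$. The local system $\mathrm{Sym}^nH^1$ corresponds to the space $W$ of degree $n$ forms in $X=-e_2^*$ and $Y=e_1^*$. Thus $e_+Y=X$ and $e_+X=0$. We identify $W^*$ with $W(n)$ by $\langle x^n,y^n\rangle=\langle x,y\rangle^n$.

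Let $\delta$ be the character of $\mathbf A_f^\times/\mathbf Q^\times$ such that the centre acts on the $f$-part of the cohomology of $W$ by $\delta(z)z_p^{-n}$. Let $N_S$ be a sufficiently high power of $\prod_{\ell\in S\setminus\{p\}}\ell$. Let $J$ be the product of the centre and the prime-to-$p$ level group of type $\Gamma_0(N_S)$. Extend $\delta$ to $J$ through the lower right entry. The idempotent
$$e_S=\prod_{\ell\mid N_S}\Big(1-\frac1\ell\sum_{i\bmod\ell}u(i/\ell)_\ell\Big)$$
acts on $(J,\delta)$-eigenspaces and is self-adjoint. It removes the Fourier coefficients of index not prime to $N_S$. Put
$$\widetilde H=e_S\,H^1(Y_{\infty,\bar{\mathbf Q}},E/\mathcal O)^{J=\delta}_{\mathfrak m},$$
where $\mathfrak m$ is the maximal ideal attached to $\bar\rho$. Conductors at $\ell\ne p$ of lifts of $\bar\rho$ are bounded. So every modular lift that is unramified outside $S$ and has the given determinant contributes to $\widetilde H$.

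Let $R$ be the universal ring for deformations of $\bar\rho|_{G_S}$ with determinant $\det V$. Let $T$ be the Hecke algebra of $\widetilde H$, a quotient of $R$, and let $\rho$ be the deformation over $T$. The form $f$ gives $\lambda:T\to\mathcal O$.

The following facts are standard [Em1, §5]. They use that $\Gamma_0(4)/\pm1$ is torsion free, that cohomology localized at $\mathfrak m$ lies in degree one, and Ihara's lemma.

**(H1)** $\widetilde H=\rho\otimes_T\mathcal H$, where $\mathcal H$ is an admissible smooth representation of $G$ with a central character, and $\mathcal H^{\mathrm{SL}_2(\mathbf Q_p)}=0$. It is the union of its subrepresentations of finite length [Em2, Theorem 2.3.8].

**(H2)** For $K=K_m$, the dual $M=\mathcal H^\vee$ is finite free over $\mathcal O[[K]]$. Put $\mathcal H^\circ=\varprojlim\mathcal H[p^j]$, $\mathcal H_E=\mathcal H^\circ[1/p]$ and $Y_K=Y_\infty/JK$. Then $\rho\otimes_T(\mathcal H_E\otimes W)^K=e_SH^1(Y_K,\delta^{-1}\otimes W)_{\mathfrak m}$, and likewise integrally.

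**(H3)** Denote by a prime the objects attached to $\delta^{-1}$ and $\rho'=\mathrm{Hom}_T(\rho,T)(-1)$. Poincaré duality on $Y_K$ is the product of evaluation on $\rho\times\rho'$ and a $T$-balanced pairing $\langle\ ,\ \rangle_K$ between $(\mathcal H_E\otimes W)^K$ and $(\mathcal H'_E\otimes W^*)^K$. The corresponding pairing between $\mathcal H[p^j]^K$ and $\mathcal H'[p^j]^K$ is perfect.

Twisting by a continuous character of $\mathrm{Gal}(\mathbf Q(\mu_{p^\infty})/\mathbf Q)$ identifies these objects with their analogues for the twisted determinant.

### The Petersson norm

Put $f^S=\sum_{(r,S)=1}a_rq^r$, and let $\bar f^S$ have the conjugate coefficients. Fix $K=K_m$ with $m$ large. The copies of the motives attached to these two forms give vectors
$$v\in(\mathcal H_E[\ker\lambda]\otimes W)^K,\qquad w\in(\mathcal H'_E[\ker\lambda]\otimes W^*)^K.$$
Equivalently, they give embeddings of $V$ and $V^*(-1)$ into cohomology. Normalize them by
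$$\langle v,w\rangle_K=1.\tag{3.1}$$
Let $\omega\in D$ and $\omega'\in D_{\rm dR}(V^*(-1))$ correspond to the de Rham classes of $f^S$ and $\bar f^S$. Choose $\eta\in D$ with $\langle\eta,\omega'\rangle=1$. Theorem B does not depend on $\nu$, so we take $\nu(\eta)=\omega$ and $\nu(\omega)=0$.

**Lemma 3.1.** $\ \Omega(\nu)\sim(k-1)!\;p^{3m}(1-p^{-1})\,L^S(A,1)$.

*Proof.* We have
$$\operatorname{tr}(F_\infty\nu)=\langle F_\infty\omega,\omega'\rangle=\pm(4\pi)^{k-1}\int_{Y_K}|f^S|^2y^{k-2}\,dx\,dy.$$
By Rankin–Selberg unfolding, the integral equals
$$\operatorname{vol}(Y_K)\,\frac{(k-1)!}{(4\pi)^k}\operatorname*{Res}_{s=1}\frac{\zeta^S(s)L^S(A,s)}{\zeta^S(2s)} .$$
The residue is $6\pi^{-2}L^S(A,1)\prod_{\ell\in S}(1+\ell^{-1})^{-1}$. The volume is $\frac\pi3N_S\prod_{\ell\mid N_S}(1+\ell^{-1})\cdot p^{3m}(1-p^{-2})$. ∎

## 4. Local theory

Let $C=\mathbf C_p$, $\tilde{\mathbf A}=W(C^\flat)$ and $\tilde{\mathbf A}^+=W(\mathcal O_C^\flat)$. Put $\mu=[\varepsilon]-1$ and $t=\log[\varepsilon]$. The element $\xi=\mu/\varphi^{-1}(\mu)=\sum_{i=0}^{p-1}[\varepsilon^{i/p}]$ generates the kernel of Fontaine's map $\theta$. Let $H=\ker\chi\subset G_p$ and $\Gamma=G_p/H$.

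For an $\mathcal O[G_p]$-module $U$ we have Fontaine's module $D(U)$, contained in $\tilde D(U)=(U\otimes\tilde{\mathbf A})^H$. We also put $\tilde D^+(U)=(U\otimes\tilde{\mathbf A}^+)^H$. The group $P$ acts on $\tilde D(U)$ by
$$u(x)=[\varepsilon^x],\qquad d(p)=\varphi,\qquad d(\chi(\sigma))=\sigma.$$
Write $\check U$ for the Tate dual of $U$.

For $z\in\tilde{\mathbf A}^H$ put $\operatorname{Res}z=\operatorname{res}_{\mu=0}\big(\mathrm{Res}_{\mathbf Z_p}(z)\frac{d\mu}{1+\mu}\big)$, where $\mathrm{Res}_{\mathbf Z_p}$ is Colmez's projection to $D(\mathbf Z_p)$. This functional is $\varphi$-invariant. Suppose $z\in\xi^{-r}(\tilde{\mathbf A}^+)^H[1/p]$. Apply the residue theorem to $\mathrm{Res}_{\mathbf Z_p}\varphi^i(z)$, substituting $1+\mu=\zeta_{p^i}e^{t/p^i}$. This gives
$$\operatorname{Res}z=p^{-i}\operatorname{Tr}_{\mathbf Q_p(\zeta_{p^i})/\mathbf Q_p}\operatorname{res}_{t=0}\big(R_i(z)\,dt\big)\qquad(i\ge1),\tag{4.1}$$
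where $R_i=\varphi^{-i}\mathrm{Res}_{\mathbf Z_p}\varphi^i$ is Tate's normalized trace. In particular,
$$z\equiv c/t\pmod{B_{\rm dR}^+}\ \text{ with } c\in E\quad\Longrightarrow\quad\operatorname{Res}z=(1-p^{-1})c.\tag{4.2}$$

We use the following results of Colmez [Co] and Colmez–Dospinescu [CD, Chapters III, VI and the main theorem]. All representations of $G$ have a central character.

**(C1)** There is an exact covariant functor $\mathbf V$ from smooth torsion representations of finite length to finite $\mathcal O[G_p]$-modules. It kills exactly the representations of finite cardinality. Every submodule of $\mathbf V(\Pi)$ is $\mathbf V(\Pi_0)$ for some subrepresentation $\Pi_0\subset\Pi$.

**(C2)** Let $U=\mathbf V(\Pi)$. The $G$-modules $\mathcal D(U)=D(U)\boxtimes\mathbf P^1$ and $\mathcal D(\check U)$ contain $\tilde D(U)$ and $\tilde D(\check U)$ as $P$-submodules. They are in perfect $G$-invariant duality, given on these submodules by $\{y,x\}=\operatorname{Res}\langle\sigma_{-1}y,x\rangle$. If $\Pi^{\mathrm{SL}_2(\mathbf Q_p)}=0$, there is a functorial $G$-map $\jmath:\mathcal D(U)\to\Pi$ with compact open kernel. It induces an injection $\tilde D(U)/\tilde D^+(U)\to\Pi$ with finite cokernel.

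**(C3)** These constructions extend to unitary Banach representations whose reduction has finite length. The map $\jmath$ factors through a Banach quotient $\Pi(U)$ of $\mathcal D(U)$. In both $\Pi(U)$ and $\Pi$, the subspace $\tilde D(U)/\tilde D^+(U)$ has finite codimension, and $N$ acts trivially on the quotient. There are inclusions
$$\tilde D^+(\check U)\subset\Pi(U)^*\subset(\Pi(U)^{\rm an})^*\subset D_{\rm rig}(\check U)\boxtimes\mathbf P^1,$$
the last being continuous. Finally, $\Pi$ is the universal unitary completion of $\Pi^{\rm an}$.

The next lemma is in [Co, VI.5] and [Do] under irreducibility assumptions. We give the argument, since we also need reducible $U$.

**Lemma 4.1.** *In the situation of (C3), $\jmath$ identifies $(U\otimes B_{\rm dR}/B_{\rm dR}^+)^H$ with the $\xi$-power torsion of $\Pi$. The $\Gamma$-finite elements are locally analytic vectors.*

*Proof.* On a space with trivial $N$-action, $\xi$ acts as $p$. So the $\xi$-power torsion of $\Pi$, and of $\Pi(U)$, is $\bigcup_r\xi^{-r}\tilde D^+/\tilde D^+$. Taking polar parts identifies this with the stated space. Surjectivity holds because $H^1(H,U^\circ\otimes\tilde{\mathbf A}^+)$ is almost zero for a lattice $U^\circ$.

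A $\Gamma$-finite element $x$ lies in $D_{{\rm dif},i}/D^+_{{\rm dif},i}$ for large $i$, by Sen–Fontaine theory. For $i$ large, the formula $R_i(l)=\varphi^{-i}\mathrm{Res}_{\mathbf Z_p}(d(p^i)l)$ defines a continuous map $(\Pi(U)^{\rm an})^*\to D^+_{{\rm dif},i}(\check U)$, by (C3). By reflexivity, the functional
$$l\mapsto p^{-i}\operatorname{Tr}\operatorname{res}_{t=0}\big(\langle\sigma_{-1}R_il,x\rangle\,dt\big)$$
is a vector $x'\in\Pi(U)^{\rm an}$. It is killed by a power of $\xi$.

By (4.1), $x$ and $x'$ pair equally with $\tilde D^+(\check U)$. That module surjects onto each $(\check U\otimes B^+_{\rm dR}/t^r)^H$, so by (4.1) again it separates $\xi$-power torsion vectors. Hence $x=x'$. ∎

For finite $U$, put
$$\mathbb A^-(U)=\varprojlim_\vartheta\,(U\otimes\tilde{\mathbf A})/[\vartheta]^{-1}(U\otimes\tilde{\mathbf A}^+),$$
where $\vartheta$ runs over the nonzero elements of the maximal ideal of $\mathcal O_C^\flat$. The elements $\varepsilon^x-1$ have arbitrarily small valuation, so $\mathbb A^-(U)$ has no nonzero $N$-invariants. Since $N$ is divisible, it has no nonzero finite $N$-stable subgroup either.

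**Lemma 4.2.** *Let $U_1,U_2$ be finite. Every $\mathcal O[P]$-linear map $F:\tilde D(U_1)\to\mathbb A^-(U_2)^H$ with open kernel is induced by a unique morphism $U_1\to U_2$.*

*Proof.* Put $\tilde F(z)=\lim_i\mu^i\,\widetilde{F(\mu^{-i}z)}\in U_2\otimes\tilde{\mathbf A}$, using arbitrary lifts from one term of the inverse limit. This is a continuous additive lift of $F$ commuting with $\mu$. It is the only one, since the difference of two such lifts has bounded and $\mu$-divisible image. By uniqueness, $\tilde F$ commutes with $\varphi$ and $G_p$.

Extend $\tilde F|_{D(U_1)}$ linearly over $\tilde{\mathbf A}$ and take $\varphi$-invariants. This gives a morphism $U_1\to U_2$. It induces $\tilde F$, because $\bigcup_i\varphi^{-i}D(U_1)$ is dense in $\tilde D(U_1)$. ∎

## 5. Fourier coefficients of étale classes

Let $\mathcal R$ be the $p$-adic completion of $\bigcup_c\mathcal O_C[[q^{1/c}]]$. It is an integral perfectoid ring. The Tate curve with basis $e_1=(\zeta_c)_c$, $e_2=(q^{1/c})_c$ maps $\operatorname{Spec}\mathcal R[1/p]$ to the compactified tower $X_\infty$.

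Elements of $W_j(\mathcal R^\flat)$ are series $\sum_{r\ge0}b_r\tilde q^{\,r}$, where $\tilde q=[q^\flat]$. For $x\in\mathbf A_f$, the element $u(x)$ acts by $\tilde q^{\,r}\mapsto[\varepsilon^{rx}]\tilde q^{\,r}$. Here $\varepsilon^x=(\zeta^{x/p^i})_i$, and $x\mapsto\zeta^x$ is the character of $\mathbf A_f/\hat{\mathbf Z}$ with $\zeta^{1/c}=\zeta_c$.

Let $z\in H^1(X_{\infty,C},\mathbf Z/p^j)$. Choose a finite level at which $z$ is defined, and an integer $c>0$ with $\gamma=u(c)$ in the level group. Pulling back $z$ gives a $\gamma$-equivariant torsor $\mathcal S$ over $\mathcal R[1/p]$. By almost purity, for each $\vartheta$ there is $y\in[\vartheta]^{-1}W_j(\mathcal S^{\flat\circ})$ with $gy-y=g$ for all $g\in\mathbf Z/p^j$. Write $(\gamma-1)y=\sum b_r\tilde q^{\,r}$ and put
$$\kappa_r(z)=\frac{b_r}{[\varepsilon^{rc}]-1}\ \bmod\ [\vartheta]^{-1}\tilde{\mathbf A}^+\qquad(r\in\mathbf Q_{>0}).$$
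This is independent of $y$ and $c$. It defines an additive map to $\mathbb A^-(\mathbf Z/p^j)$, which we extend $\mathcal O$-linearly. Write $\kappa=\kappa_1$. Then
$$\kappa\circ u(x)=[\varepsilon^x]\kappa,\qquad\kappa\circ d(r)=\kappa_r,\qquad\kappa_p=\varphi\kappa,\qquad\kappa\circ d(\chi(\sigma))\sigma=\sigma\kappa\quad(\sigma\in G_p).\tag{5.1}$$
The third identity follows by replacing $y$ with $\varphi(y)$. The others follow from the action on the Tate curve. Namely, $d(r)$ substitutes $q^{1/r}$ for $q$, and $d(\chi(\sigma))\sigma$ acts by $\sigma$ on coefficients, where $\chi(\sigma)$ is taken in $\hat{\mathbf Z}^\times$.

Non-Eisenstein classes extend uniquely over the cusps. For $z\in\mathcal H$ we may therefore put
$$\mathcal K(z)=\big(x\mapsto\kappa(x\otimes z)\big)\in\varinjlim_I\mathbb A^-\big((\rho/I\rho)^\vee\big)^H,$$
where $I$ runs over the open ideals of $T$. By (5.1), $\mathcal K$ is $T[P]$-linear. Let $\mathbf V(\mathcal H)$ be the direct limit over subrepresentations of finite length. By Lemma 4.2, $\mathcal K\circ\jmath$ is induced by a $T[G_p]$-linear map
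$$\mathbf k:\mathbf V(\mathcal H)\to\rho^\vee .$$

**Lemma 5.1.** *Suppose $j=1$ and $\kappa_r(z)=0$ for all $r>0$. Then the torsor $z$ is trivial over $\mathcal O_L[[q^{1/c}]][1/p]$, for some finite extension $L/\mathbf Q_p$.*

*Proof.* We have $b_0=0$, since $\gamma$ acts trivially on the fibre at $q=0$. The quotients $b_r/(\varepsilon^{rc}-1)$ are bounded. For $rc\notin\mathbf Z$ the denominators have bounded valuation. So these quotients are the coefficients of an element of $\mathcal R^\flat[1/\vartheta]$. Subtracting it from $y$, we may assume $\gamma y=y$.

Then $y^p-y$ is a $\gamma$-invariant series, hence a constant. After subtracting a constant from $y$, we have $y^p=y$, which trivializes $\mathcal S$. By henselian approximation the trivialization exists over some $\mathcal O_C[[q^{1/c'}]][1/p]$. It is determined by its value at $q=0$, so it descends as stated. ∎

## 6. Injectivity

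**Proposition 6.1.** *The map $\mathbf k$ is injective. Consequently $\mathcal K$ is injective.*

The consequence follows from (C2). On a subrepresentation of finite length, $\ker\mathcal K$ is finite and $N$-stable. Its vectors are therefore fixed by $N$, and so, being smooth, by $\mathrm{SL}_2(\mathbf Q_p)$.

Suppose $\mathbf k$ is not injective. By (C1) there is an irreducible $\pi\subset\mathcal H[\mathfrak m]$ with $\mathbf V(\pi)\subset\ker\mathbf k$. We may assume it is absolutely irreducible. By (C2), $\mathcal K(\pi)$ is finite, hence zero. So $\kappa$ vanishes on $Z=\bar\rho\otimes\pi$.

For $z\in Z$, consider the function $a\mapsto\kappa(d(a)z)$ on $\mathbf A_f^\times$. By (5.1) it vanishes unless $a_\ell$ is integral for all $\ell\neq p$. Because of $e_S$, it vanishes unless $a_\ell$ is a unit for all $\ell\mid N_S$. It satisfies the Hecke recursion at each $\ell\notin S$. It vanishes when $a$ is a unit away from $p$, since $Z$ is $G$-stable. Hence it is zero, and all $\kappa_r$ vanish on $Z$.

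We use the integral models of [KM, Chapters 10, 12, 13], with tame level $\Gamma_1(N_S)$. By Lemma 5.1, each $z\in Z$ is unramified along the component of the special fibre that contains the cusp.

Let $I_1$ be the pro-$p$ Iwahori subgroup, and let $\mathcal X$ be the semistable model of level $I_1$. Each connected component of its special fibre consists of two Igusa curves crossing at the supersingular points. The normalizer of $I_1$ permutes all these curves transitively. So a class in $Z^{I_1}$ is unramified along all of them.

By logarithmic purity [Mo, Theorem 3.3], such a class extends to a Kummer étale torsor over $\mathcal X$. This torsor is étale, since its group is a $p$-group. Thus
$$0\ne Z^{I_1}\subset H^1(\mathcal X_{\bar{\mathbf F}_p},\mathbf F).\tag{6.1}$$

### 6.1 The case where $\bar\rho|_{G_p}$ is not scalar

Let $k_\infty\subset\bigcup_i\bar{\mathbf F}_p((q^{1/p^i}))$ be the union of the function fields of the components containing the cusp. Restriction gives $r:Z\to H^1(k_\infty,\mathbf F)$.

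The group $N$ acts trivially on $k_\infty$. For $\sigma$ in the Weil group, put $t_\sigma=d(\chi(\sigma)p^{-\deg\sigma})$. Then $t_\sigma\sigma$ acts on $k_\infty$ as a power of absolute Frobenius, hence trivially on cohomology. So $r$ factors through $\bar\rho\otimes\pi_N$ and is invariant under each $t_\sigma\sigma$.

By the classification of irreducible representations, either $\pi_N=0$, or $\pi$ is a principal series and $\dim\pi_N=1$. In the first case put $\rho_0=\bar\rho$. In the second case put $\rho_0=\sum_\sigma(c_\sigma\sigma-1)\bar\rho$, where $t_\sigma$ acts on $\pi_N$ by $c_\sigma$. In both cases $\rho_0$ is nonzero and $G_p$-stable, and $r(\rho_0\otimes\pi)=0$.

The Igusa tower is totally ramified at the supersingular points. So $\rho_0\otimes\pi^{I_1}$ restricts to zero on every Igusa curve of level $I_1$. It therefore lies in the cohomology of the dual graph.

On supersingular points, the normalizer of $I_1$ acts through the determinant. Hence $\sigma$ acts on the cohomology of the graph as $\pm h_\sigma$, where $h_\sigma$ is an element of the normalizer with $\det h_\sigma=\det t_\sigma^{-1}$. The identity $\sigma\otimes1=\pm1\otimes h_\sigma$ forces both $\sigma|_{\rho_0}$ and $h_\sigma|_{\pi^{I_1}}$ to be scalar.

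In the first case this contradicts the hypothesis on $\bar\rho$. In the second case it is false for $\deg\sigma=1$, because $h_\sigma$ then exchanges the two standard lines of $\pi^{I_1}$.

### 6.2 Patching

Let $R_\ell$ be the framed local deformation ring with fixed determinant. For $\ell\ne p$ it is a reduced, flat complete intersection of relative dimension $3$; see [BKM, §4]. The ring $R_p$ is flat and geometrically integral, of relative dimension $6$ [BIP].

For a Taylor–Wiles set $\Sigma$, let $R_\Sigma$, $\Delta_\Sigma$ and $\mathcal H_\Sigma$ be the usual objects of level $\Sigma$. Then $\mathcal H_\Sigma$ is injective over $\mathcal O[\Delta_\Sigma]$, with invariants $\mathcal H$. We use the patching method of [Ki] in the following standard form.

> Let $R_p'$ be a complete local $R_p$-algebra, flat and geometrically integral of relative dimension $4+c$ over $\mathcal O$. Let $N_\Sigma$ be modules over $R_\Sigma\hat\otimes_{R_p}R_p'$ with $\Delta_\Sigma$-coinvariants $N_\varnothing$. Suppose they are finite free over $\mathcal O[[s_1,\dots,s_c]][\Delta_\Sigma]$, acting through that ring.
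>
> Patching gives a reduced equidimensional ring $R_\infty$, which is a power series ring over $R_p'\hat\otimes\widehat\bigotimes_{\ell\in S\setminus\{p\}}R_\ell$. It also gives a maximal Cohen–Macaulay $R_\infty$-module $N_\infty$, and an ideal $\mathfrak a$ such that $R_\infty/\mathfrak a$ surjects onto $R\hat\otimes_{R_p}R_p'$ and $N_\infty/\mathfrak a=N_\varnothing$.

A modular point lies on exactly one component of each $R_\ell$. So $N_\infty$ is faithful if the support of $N_\varnothing$ contains a modular point for every choice of components of the $R_\ell$, $\ell\ne p$.

Such points come from [Ge, §3.1]. Under (TW), given one potentially Barsotti–Tate modular lift, there is another on any prescribed components at the primes of $S\setminus\{p\}$. It has the same determinant and lies on the same potentially Barsotti–Tate component at $p$.

### 6.3 The case where $\bar\rho|_{G_p}$ is scalar

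After twisting, we may assume that $\bar\rho$ is unramified at $p$, and that $\delta$ has finite order and is tame at $p$. Then $\delta|_{\mathbf Z_p^\times}\ne1$, because $\det\bar\rho$ is unramified.

The dual graph contributes nothing at $\mathfrak m$, since its eigensystems have local residual semisimplification of the form $\psi\oplus\psi\bar\chi$. On the two types of Igusa curve, inertia acts through $\mathrm{diag}(\mathbf F_p^\times,1)$ and $\mathrm{diag}(1,\mathbf F_p^\times)$ respectively. These actions have order prime to $p$, so they are trivial on the $\mathfrak m$-parts of cohomology. The two types therefore lie in different eigenspaces for the finite torus. The normalizer of $I_1$ exchanges them.

Let $H^{\rm ord}$ be the $U_p$-ordinary part of the $\mathrm{diag}(1,\mathbf F_p^\times)$-invariants of $\widetilde H^{I_1}$. The classical description of the ordinary $p$-divisible group of $J_1(N_Sp)$ ([Gr, §12], [W, §2.1]) gives an exact sequence
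$$0\to H_0\to H^{\rm ord}\to H_1\to0$$
with the following properties.

- $H_0$ is the contribution of the special fibre to this eigenspace.
- $G_p$ acts on $H_0$ by an unramified character $\Psi$ with values in the Hecke algebra (including $U_p$). It acts on $H_1$ by $\Psi'=\Psi^{-1}\det\rho$.
- $H_1^\vee$ is cyclic over that Hecke algebra. This is the $q$-expansion principle for logarithmic differentials on the Igusa curve.

The same holds at Taylor–Wiles levels.

Write $(H^{\rm ord})^\vee=\mathrm{Hom}_T(\rho,L)$, and let $\phi:\rho\to L$ generate $H_1^\vee$. The largest $G_{\mathbf Q}$-stable submodule of $H_0$ is dual to $\mathrm{Hom}_T(\rho,L/L')$, where $L'$ is the Hecke submodule generated by $\phi(\rho)$. By (6.1), $L/L'\ne0$. This quotient is killed by the entries of $\rho(\sigma)-\Psi(\sigma)$ for all $\sigma\in G_p$.

Up to a constant twist, deformations of $\bar\rho|_{G_p}$ factor through the maximal pro-$p$ quotient of $G_p$. This group is free on a Frobenius element $\sigma_1$ and an inertial element $\sigma_2$, and $\det\rho(\sigma_2)\ne1$. Adjoining the parameter $\Psi(\sigma_1)$ to $R_p$ gives a power series ring over $\mathcal O$ in seven variables. Over it, consider the $2\times4$ matrix
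$$\big(\rho(\sigma_1)-\Psi'(\sigma_1)\ \big|\ \rho(\sigma_2)-\Psi'(\sigma_2)\big).$$
Let $L_p$ be its cokernel, and let $R_p'$ be the quotient of the ring by its $2\times2$ minors.

Since the determinant is fixed and $\det\rho(\sigma_2)\ne1$, this matrix vanishes only at the closed point. The same is true with $\Psi$ in place of $\Psi'$.

Consider the scheme that also records a quotient line on which $G_p$ acts by $\Psi'$. It is connected and formally smooth of relative dimension $4$: its coordinates are the line, $\Psi(\sigma_1)$ and two off-diagonal entries. It is isomorphic to $\operatorname{Spec}R_p'$ away from the closed point. So the minors have the generic codimension $3$. By the Eagon–Northcott and Buchsbaum–Rim complexes [BV, §2], $R_p'$ is Cohen–Macaulay and $L_p$ is a maximal Cohen–Macaulay module. It follows that $R_p'$ is flat and geometrically integral, and that $L_p$ has rank one.

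Patch the modules $L$ together with the maps $\phi$, taking $c=0$. We obtain
$$\phi_\infty:L_p\otimes_{R_p'}R_\infty\to L_\infty .$$
Both modules are maximal Cohen–Macaulay. The target is faithful, by §6.2 applied to an ordinary lift occurring in $L$. The cokernel is supported over the closed point of $R_p'$, hence in codimension at least $5$.

Thus $\phi_\infty$ is generically an isomorphism, and hence injective. If its cokernel were nonzero, it would have depth at least $\dim R_\infty-1$, which is impossible. So $\phi_\infty$ is onto and $L'=L$. This contradiction proves Proposition 6.1. ∎

## 7. The big Hecke algebra

**Proposition 7.1.** *The map $\mathbf k:\mathbf V(\mathcal H)\to\rho^\vee$ is an isomorphism, and $\mathcal H[\mathfrak m]$ has finite length. The ring $T$ is reduced and $\dim T\le3$.*

*Proof.* By Proposition 6.1, $\mathbf V(\mathcal H[\mathfrak m])$ is finite. So $\mathrm{SL}_2(\mathbf Q_p)$ acts trivially on the quotient of $\mathcal H[\mathfrak m]$ by some subrepresentation of finite length. That quotient is admissible, hence finite.

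Let $\psi_i$ be the character of $K_i/K_{i+1}\cong\mathfrak{sl}_2(\mathbf F_p)$ attached to a matrix with irreducible characteristic polynomial. For large $i$, the ring $T$ acts semisimply on $(\mathcal H_E\otimes W\otimes\psi_i)^{K_i}$, through newforms that are supercuspidal at $p$. By (H2), the natural lattice in this space reduces modulo $\varpi$ to a sum of copies of $(\mathcal H^\circ/\varpi)^{K_i}$.

An endomorphism of $\mathcal H^\circ$ that kills all these spaces is therefore divisible by $\varpi$. By iteration it is zero. So $T$ is reduced and these supercuspidal points $x$ are Zariski dense. By (2.1) their tangent spaces have dimension at most $2$, so $\dim T\le3$.

The dual map $\rho\to\mathbf V(\mathcal H)^\vee$ is onto. At each $x$ its target is nonzero, because the $x$-eigenspace of $\mathcal H_E$ is infinite dimensional. Its source $\rho_x|_{G_p}$ is absolutely irreducible, by local-global compatibility at $p$. So the map is injective at each $x$, and hence injective. ∎

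We identify $\mathbf V(\mathcal H)=\rho^\vee$ by $\mathbf k$, and likewise for $\mathcal H'$.

By prime avoidance we can choose $s_1,s_2\in\ker(R\to\mathcal O)$ with the following properties.

- $T/(\varpi,s_1,s_2)$ is finite.
- $ds_1,ds_2$ is dual to a basis $a,b$ of $H^1(G_S,A)$ such that
$$\exp^*a=\alpha\tau+\alpha'\nu,\qquad\exp^*b=\beta\nu .\tag{7.1}$$

Indeed, the second condition can be met by (2.1). The first is then arranged by changing the $s_i$ within the square of the kernel.

**Proposition 7.2.** *The modules $M$ and $M'$ are flat over $\mathcal O[[s_1,s_2]]$. Moreover $R=T$, and $T_s=T/(s_1,s_2)$ is a finite flat complete intersection over $\mathcal O$.*

*Proof.* We use miracle flatness [GN, Proposition A.30]: a Cohen–Macaulay module over $\Lambda[[K]]$, with $\Lambda$ regular local, is $\Lambda$-flat if its dimension is at least $\dim\Lambda$ plus the dimension of its closed fibre.

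By (H2), $M$ is Cohen–Macaulay of dimension $4$. The fibre $M/(\varpi,s_1,s_2)$ is dual to a representation of $G$ of finite length. Such a dual has dimension at most $1$ over $\mathbf F[[K]]$ [PT]. So $M$ is flat, and the same argument applies to $M'$. By exactness of $\mathbf V$, the module $\rho=\mathbf V(\mathcal H)^\vee$ is finite free over $\mathcal O[[s_1,s_2]]$.

Now apply §6.2 with $R_p'=R_p$, $c=2$ and $N_\Sigma=\mathbf V(\mathcal H_\Sigma)^\vee$. The freeness hypothesis follows from exactness of $\mathbf V$. After twisting $\delta$ to have finite order, the types $\psi_i$ give a potentially Barsotti–Tate modular lift. So $N_\infty$ is faithful, and $\operatorname{Spec}R=\operatorname{Spec}T$ as sets.

Hence $\dim R=3$. By the Euler characteristic formula, $R$ has a presentation over $\mathcal O$ with two more generators than relations. So $R$ is a complete intersection. Each of its components contains a classical point, where $R$ is regular by §2. Therefore $R$ is reduced and $R=T$. ∎

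Let $\eta_s$ generate the congruence ideal $\lambda(\mathrm{Ann}_{T_s}\ker\lambda)$. By the Wiles–Lenstra criterion [BKM, Theorem 1.1], $\eta_s$ generates the Fitting ideal of the cotangent module of $T_s$ at $\lambda$.

The cotangent module of $R$ at $\lambda$ has $\mathcal O$-dual $H^1(G_S,A^\circ)$, and its torsion is dual to $H^2(G_S,A^\circ)$. Dividing it by $ds_1,ds_2$ gives
$$\operatorname{Fitt}H^2(G_S,A^\circ)\cdot\textstyle\bigwedge^2H^1(G_S,A^\circ)=\mathcal O\,\eta_s\,(a\wedge b).$$
By (7.1) and Lemma 3.1, Theorem B is now equivalent to
$$\boxed{\ \eta_s\,\alpha\beta\,(k-1)!\;p^{3m}(1-p^{-1})\sim1.\ }\tag{7.2}$$

## 8. Poincaré duality and $D\boxtimes\mathbf P^1$

Put $\Pi_s=\mathcal H^\circ[s_1,s_2]$, and define $\Pi'_s$ likewise. The $\mathcal O$-dual of $\Pi_s$ is $M_s=M/(s_1,s_2)M$. Write $\rho_s=\rho\otimes_TT_s$ and $T_s^*=\mathrm{Hom}_{\mathcal O}(T_s,\mathcal O)$. By §7,
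$$\mathbf V(\Pi_s)=\mathrm{Hom}_{\mathcal O}(\rho_s,\mathcal O),\qquad\mathbf V(\Pi_s')=\rho_s(1)\otimes_{T_s}T_s^*.$$
The Tate dual of $\mathbf V(\Pi_s)$ is $\rho_s(1)$. By flatness we have the Koszul resolution
$$0\to M\to M^2\to M\to M_s\to0.\tag{8.1}$$

Write $\mathbf H^i=\varinjlim_lH^i(K_l,-)$, using continuous cohomology. The $K_l$ are Poincaré duality groups of dimension $3$. Choose orientations $\operatorname{tr}_{K_l}:H^3(K_l,\mathbf Z_p)\cong\mathbf Z_p$ compatible with corestriction. They are compatible with conjugation by $G$, since the adjoint action has determinant one.

By (H2), $H^i(K_l,M/p^j)$ vanishes for $i\ne3$. For $i=3$ it is dual to $\mathcal H[p^j]^{K_l}$, so by (H3) it equals $\mathcal H'[p^j]^{K_l}$. In both dualities, restriction is adjoint to corestriction. Using (8.1), we obtain $T[G]$-linear identifications
$$\mathbf H^3(M/p^j)=\mathcal H'[p^j],\qquad\mathbf H^0(M_s/p^j)=0,\qquad\mathbf H^1(M_s/p^j)=\Pi_s'/p^j.\tag{8.2}$$

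Similarly $H^3(K,M\otimes W^*)=(\mathcal H'_E\otimes W^*)^K$. Under this identification,
$$\langle v,w\rangle_K=\operatorname{tr}_K(v\cup w).\tag{8.3}$$
To check this, work modulo $p^j$ with a lattice in $W$. By (H2), $v$ is a corestriction from a level at which the coefficients are constant. At that level (8.3) is the definition.

**Proposition 8.1.** *There is an exact sequence of $T_s[G]$-modules*
$$0\to M_s\to\mathcal D(\rho_s(1))\xrightarrow{\ \Theta\ }\Pi_s',$$
*in which the first map is the transpose of $\jmath$, and $\Theta$ is given by the connecting map and (8.2). On $\tilde D(\rho_s(1))$ we have $\Theta=\jmath\circ\Phi$, for an isomorphism*
$$\Phi:\rho_s(1)\xrightarrow{\ \sim\ }\rho_s(1)\otimes_{T_s}T_s^*.$$

*Proof.* Work modulo $p^j$, and write $\mathcal D=\mathcal D(\rho_s(1)/p^j)$. By (C2), the transpose of $\jmath$ has open image and finite kernel. The kernel consists of smooth vectors, so it is zero by (8.2). The cokernel is smooth, so the connecting map sends it to $\mathbf H^1(M_s/p^j)=\Pi_s'/p^j$. This defines $\Theta$.

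Exactness follows from $\mathbf H^0(\mathcal D)=0$. To see this vanishing, note that a vector fixed by $u(p^i)$ has restriction zero to $\mathbf Z_p$, because $[\varepsilon]^{p^i}-1$ acts invertibly on $D(\rho_s(1)/p^j)$. Applying this to the translates of a smooth vector shows that the vector is zero.

Lemma 4.2, applied to $\mathcal K\circ\Theta$, gives $\Phi$. Since $\mathcal K$ is injective, $\Theta=\jmath\circ\Phi$. The kernel of $\Theta$ is compact, so it contains no $\tilde D(U)$ with $U\ne0$. Hence $\Phi$ is injective. Its source and target have equal length, so it is bijective. Now pass to the limit over $j$. ∎

Put $\Pi=\mathcal H_E[\ker\lambda]$ and $\Pi'=\mathcal H_E'[\ker\lambda]$. Thus $\mathbf V(\Pi)=V^*$ and $\mathbf V(\Pi')=V(1)$.

The ring $T_s$ is Gorenstein. So $\lambda\in T_s^*$ is the product of a generator of $T_s^*$ and a generator of $\mathrm{Ann}(\ker\lambda)$. It follows that the composite
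$$V(1)=\mathbf V(\Pi')\subset\mathbf V(\Pi_s')[1/p]\xrightarrow{\Phi^{-1}}\rho_s(1)[1/p]\xrightarrow{\ \lambda\ }V(1)\tag{8.4}$$
equals $\eta_s\,g$ for some $g\in\mathrm{Aut}_{\mathcal O[G_p]}(V^\circ)$.

The forms $f^S$ and $\bar f^S$ are $p$-depleted. Hence $v$ and $w$ are killed by $\sum_{i=0}^{p-1}u(i/p)$, acting diagonally. Since $N$ acts unipotently on $W$, their components in $\Pi$ and $\Pi'$ are $\xi$-power torsion. By Lemma 4.1 and Proposition 8.1, $w=\Theta(\tilde w)$ for some $\tilde w\in\tilde D(\rho_s(1))\otimes W^*$. Define a cocycle on $K$ by
$$\gamma(x)=(x-1)\tilde w\in M_s\otimes W^*.$$

The tangent vectors $a$ and $b$ are maps $T\to E[s]/(s^2)$. Let $\Pi_a,\Pi_b\subset\mathcal H_E$ be the subspaces killed by their kernels. By flatness these are self-extensions of $\Pi$. We write $a\cup$ and $b\cup$ for their connecting maps.

**Corollary 8.2.** $\ \operatorname{tr}_K(a\cup b\cup v\cup\gamma)=\pm1$.

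*Proof.* By the construction of $\Theta$, the double connecting map of (8.1) sends $\gamma$ to $w\in H^3(K,M\otimes W^*)$. Up to sign, that map is adjoint to the double connecting map of the dual complex.

The dual complex is the splice of multiplication by $s_2$ on $\mathcal H_E$ and multiplication by $s_1$ on $\mathcal H_E[s_2]$. On classes with values in $\Pi$, its two connecting maps can be computed inside $\Pi_b$ and $\Pi_a$. So it sends $v$ to the image of $a\cup b\cup v$. Now use (8.3) and (3.1). ∎

## 9. The computation

### 9.1 The classical vectors

Let $\omega^*,\eta^*\in D_{\rm dR}(V^*)$ be dual to $\omega,\eta$. The lattice $V^*\otimes B_{\rm dR}^+$ has basis $t^{n+1}\omega^*,\ \eta^*$. Lemma 4.1 therefore gives locally analytic vectors $t^i\omega^*$ and $t^i\eta^*$ in $\Pi$, with
$$t^i\omega^*=0\quad(i>n),\qquad t^i\eta^*=0\quad(i\ge0).$$
On these vectors $e_+=t$ and $h=2\nabla-n$, where $\nabla$ is the derivative of the $\Gamma$-action.

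Let $v_0\in\Pi$ be the coefficient of $Y^n$ in $v$, and put $w_0=\langle w,X^n\rangle\in\Pi'$. Both are killed by $\xi$.

**Lemma 9.1.** *We have $v_0=\pm t^n\omega^*$ and $w_0=\pm t^{-1}\eta\otimes\varepsilon$.*

*Proof.* The graded piece of the de Rham comparison isomorphism with values in holomorphic forms is the Hodge–Tate map [Fa, DLLZ]. It is the composite of the relative Hodge–Tate map of $W$ and the edge map from $H^1(\hat{\mathcal O})$ to $\Omega^1(-1)$.

On the Tate curve, the first map takes the coefficient of $Y^n$ and multiplies it by $(dz/z)^n$. The second map sends the cocycle $u(1)\mapsto\sum b_rq^r$ to $\pm\sum_{r\in\mathbf Z}b_rq^r\,dq/q$.

Let $x\in V$, and scale so that the class $x\otimes v_0$ is integral. Modulo each $p^j$ it is defined at a level containing $u(1)$. The series $(u(1)-1)y$ of §5 is a cocycle representing its image in Witt vector cohomology. Applying $\theta$ gives its image in the cohomology of $\hat{\mathcal O}$. The denominators $[\vartheta]$ can be chosen independently of $j$.

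Let $j\to\infty$. We find that $\theta(\mu\,\kappa(x\otimes v_0))$ is, up to sign, the first Fourier coefficient of the Hodge–Tate image of $v(x)$. That image is $\theta(t^{n+1}\omega^*(x))\,f^S$. Since $a_1=1$ and $\mu\equiv t\pmod{t^2}$, we get $v_0=\pm t^n\omega^*$.

For $w$ the argument is the same, after the twist $W^*=W(n)$. The functional dual to $\omega'$ is $t^{-1}\eta\otimes\varepsilon\in V(1)\otimes B_{\rm dR}$. ∎

The equations $hv=0$ and $e_+v=0$ now determine the other components of $v$:
$$v=\pm\sum_{i=0}^n(-1)^i\,t^i\omega^*\otimes e_+^{\,n-i}Y^n.\tag{9.1}$$

### 9.2 The two deformations

By Kato's description of the dual exponential [Ka, II.1.4.1], a class $c\in H^1(\mathbf Q_p,A)$ becomes $\log\chi\cdot\exp^*(c)$ in $H^1(\mathbf Q_p,A\otimes B_{\rm dR}^+)$. So for $c=a$ or $b$, we may identify $\mathbf V(\Pi_c)\otimes B_{\rm dR}^+$ with $(V^*\otimes B_{\rm dR}^+)[s]/(s^2)$. The vectors $t^i\omega^*$ and $t^i\eta^*$ then lift to locally analytic vectors of $\Pi_c$, denoted by the same symbols. On them
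$$\nabla=t\frac d{dt}-s\cdot{}^t\!\exp^*(c).$$
By (7.1),
$$\text{in }\Pi_a:\ \ \nabla(t^{-1}\eta^*)=(-1+s\alpha)\,t^{-1}\eta^*,$$
$$\text{in }\Pi_b:\ \ \nabla(t^i\omega^*)=i\,t^i\omega^*-s\beta\,t^i\eta^*,\qquad\nabla(t^i\eta^*)=i\,t^i\eta^*.$$

**Lemma 9.2.** *In $\Pi_b$, for $0\le i\le n$,*
$$e_-(t^i\omega^*)=i(n+1-i)\,t^{i-1}\omega^*-s\beta\,(n+1-2i)\,t^{i-1}\eta^*.$$
*The last term vanishes unless $i=0$.*

*Proof.* The Casimir operator $\mathsf C=h^2+2h+4e_-e_+$ is a continuous $G$-endomorphism of $\Pi_b^{\rm an}$. By (C3) it extends to $\Pi_b$, so it induces an endomorphism of $\mathbf V(\Pi_b)$.

The vectors $t^n\omega^*$ and $t^{-1}\eta^*$ are killed by $e_+$ and have $h$-weights exactly $n$ and $-n-2$. So $\mathsf C-n(n+2)$ kills them. These vectors generate $\mathbf V(\Pi_b)\otimes t^{-1}B^+_{\rm dR}/B_{\rm dR}^+$ over $(E\otimes C)[s]$. Hence $\mathsf C=n(n+2)$ on $\mathbf V(\Pi_b)$, and therefore on all the vectors of Lemma 4.1.

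It follows that $e_-e_+=(n-\nabla)(\nabla+1)$ on those vectors. Apply this to $t^{i-1}\omega^*$. ∎

### 9.3 The triple product

The class $a\cup b\cup v\cup\gamma\in H^3(K,E)$ is a Yoneda product of three extensions of admissible Banach representations of $K$. The last is the extension
$$0\to E\to Z_\gamma\to\Pi\otimes W\to0$$
defined by $\gamma$.

Passing to locally analytic vectors is exact on admissible representations [ST]. So the image of this class under Lazard's isomorphism is the Yoneda product $\mathsf c\in H^3(\mathfrak{sl}_2,E)$ of the resulting extensions of $\mathfrak{sl}_2$-modules. For the uniform group $K$, Lazard's isomorphism is integral for the Lie lattice $p^m\mathfrak{sl}_2(\mathbf Z_p)$ [HKN]. Corollary 8.2 thus gives
$$p^{3m}\,\mathsf c(e_+,h,e_-)\sim1.\tag{9.2}$$

We compute $\mathsf c$ in three steps. Put $v'=t^{-1}\eta^*\otimes X^n$.

**First connecting map.** Lift $v$ to $\hat v\in\Pi_b\otimes W$ by formula (9.1). Then $e_+\hat v=0$ and $h\hat v=0$. In $e_-\hat v$, the terms not involving $s$ cancel. Since $e_+^nY^n=n!\,X^n$, Lemma 9.2 gives
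$$e_-\hat v=\pm s\,(n+1)!\,\beta\,v'.$$
So $b\cup v$ is the cocycle that vanishes on $e_+$ and $h$ and takes the value $\pm(k-1)!\,\beta\,v'$ on $e_-$.

**Second connecting map.** In $\Pi_a\otimes W$ we have $e_+v'=0$ and $(h+2)v'=2s\alpha v'$. Lift the preceding cocycle by the same formula and take its coboundary. We find that $a\cup b\cup v$ vanishes on $(e_+,h)$ and $(e_+,e_-)$. On $(h,e_-)$ it takes the value $\pm2(k-1)!\,\alpha\beta\,v'$.

**Third connecting map.** Lift this cocycle to $Z_\gamma$, keeping its zero values. The coboundary at $(e_+,h,e_-)$ is $e_+$ applied to the lifted value at $(h,e_-)$. The vector $v'$ is fixed by $u(\mathbf Z_p)$, so $x\mapsto\gamma(u(x))(v')$ is additive on $p^m\mathbf Z_p$. Therefore
$$\mathsf c(e_+,h,e_-)=\pm2(k-1)!\,\alpha\beta\cdot p^{-m}\gamma(u(p^m))(v').\tag{9.3}$$

It remains to compute the last factor. Let $\tilde y\in\xi^{-1}\tilde D^+(V^*)$ have polar part $t^{-1}\eta^*$, and put $\tilde w_0=\langle\tilde w,X^n\rangle$. The inclusion of $M_s$ is the transpose of $\jmath$, so
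$$\gamma(u(p^m))(v')=\big\{([\varepsilon]^{p^m}-1)\tilde w_0,\ \tilde y\big\}.$$

This pairing depends only on the image of $\tilde w_0$ in $\tilde D(V(1))$. By (8.4) and Lemma 9.1, that image lies in $\xi^{-1}\tilde D^+(V(1))$ and has polar part $\pm\eta_s\,t^{-1}g(\eta)\otimes\varepsilon$.

The automorphism $g$ preserves the Hodge line. So $\eta^*(g\eta)$ is an eigenvalue of $g$. It is a unit, because $g$ is an automorphism of the lattice $V^\circ$.

Finally, $[\varepsilon]^{p^m}-1\equiv p^mt\pmod{t^2}$. The function whose residue we must take therefore has polar part $p^m\eta_s/t$, up to a unit of $\mathcal O$. By (4.2),
$$p^{-m}\gamma(u(p^m))(v')\sim(1-p^{-1})\,\eta_s.$$
Substituting this into (9.3) and (9.2) gives (7.2). This proves Theorem B, and with it Theorem A. ∎
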